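# Serre's question on thin sets in degree three, and dimension growth without loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the thin set defined by a degree three cover of $\mathbb P^m_{\mathbb Q}$ has $O(B^m)$ points of height at most $B$. This answers a question of Serre in degree three. We also prove that a geometrically integral variety $X\subset\mathbb P^n_{\mathbb Q}$ of dimension $m$ and degree $d\ge3$ has $O_{d,n}(B^m)$ such points. Both bounds come from asymptotic formulae with power-saving error terms. The main tool is an extension of Walsh's auxiliary hypersurface theorem that can be iterated in every codimension.

## 1. Introduction

For $Z\subset\mathbb P^n$, let $Z(B)$ be the set of rational points of $Z$ of height at most $B$, and put $N(Z,B)=\#Z(B)$. Serre [Se, p. 178] asked whether every thin set $T\subset\mathbb P^m(\mathbb Q)$ satisfies
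$$N(T,B)\ll_T B^m(\log B)^{\gamma}\quad\text{for some }\gamma .$$

### Previous results

**Covers.** Let $T=f(Z(\mathbb Q))$, where $Z$ is integral and $f:Z\to\mathbb P^m$ is dominant and generically finite of degree $d\ge2$. Cohen and Serre obtained the exponent $m+\frac12$. The best general result is due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen [BCSSV]. They answer Serre's question for $d\ge4$, and for $d=2,3$ they prove
$$N(T,B)\ll_f B^{m-1+2/\sqrt d}(\log B)^{O(1)}.$$
For $d=3$ the exponent is $m+0.1547\ldots$. Better bounds are known for $m\le2$ (Serre, Broberg [Br]), and in large dimension under additional hypotheses (for example [HP], [BPW1]). See [BPW2] for a survey.

**Subvarieties.** The uniform dimension growth conjecture states that $N(X,B)\ll_{d,n,\varepsilon}B^{\dim X+\varepsilon}$ for integral $X\subset\mathbb P^n$ of degree $d\ge2$. It was proved by Heath-Brown [HB] for $d=2$, by Browning, Heath-Brown and Salberger [BHS] for $d\ge6$, and by Salberger [Sa] for $d\ge4$. Salberger also treated $d=3$ with a constant depending on $X$. The recent preprint [DG], which we do not use, announces the conjecture for $d=3$.

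The factor $B^\varepsilon$ was removed for $d\ge5$ by Castryck, Cluckers, Dittmann and Nguyen [CCDN]. For $d=4$ it was replaced by a power of $\log B$ in [BCN], [BCK].

### New results

Put
$$\theta(k,\delta)=\Big(1+\frac1k\Big)\delta^{-1/k},\qquad \eta_m=\frac{1-\theta(m,3)}{4m}.$$
The numbers $\theta(k,3)$ increase with $k$. They are less than $1$ because $(1+1/k)^k<3$, so $\eta_m>0$.

**Theorem 1.**

(a) *Let $Z$ be an integral variety and $f:Z\to\mathbb P^m$ a dominant, generically finite morphism of degree $3$, both over $\mathbb Q$. Then*
$$N(f(Z(\mathbb Q)),B)\ll_f B^m .$$

(b) *Let $m\ge2$ and $e\ge1$. Let $F=y^3+f_1y^2+f_2y+f_3$ be absolutely irreducible, where $f_i\in\mathbb Z[x_0,\dots,x_m]$ is a form of degree $ie$. Let $T_F$ be the set of $x\in\mathbb P^m(\mathbb Q)$ for which $F(y,x)$ has a rational root. Then, for some $c_F\ge0$,*
$$N(T_F,B)=c_FB^m+O_F(B^{m-\eta_m}).$$

**Theorem 2.** *Let $X\subset\mathbb P^n_{\mathbb Q}$ be a geometrically integral closed subvariety of dimension $m\ge2$ and degree $d\ge3$. Then*
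$$N(X,B)=c_XB^m+O_{d,n}(B^{m-\eta_m}),\qquad 0\le c_X\ll_{d,n}1 .$$
*In particular $N(X,B)\ll_{d,n}B^m$. Moreover, $c_X>0$ if and only if $X$ contains an $(m-1)$-plane defined over $\mathbb Q$.*

The constants $c_F$ and $c_X$ are given in (8). Together with [BCSSV], Theorem 1 answers Serre's question for all covers of degree at least $3$. We do not settle degree $2$. Both theorems would be false as stated in that degree, since $y^2=x_0^2+x_1x_2$ has $\asymp B^2\log B$ points.

The proofs rest on a covering theorem. It extends to all dimensions Salberger's covering of the points of a surface by curves of bounded degree and isolated points [Sa].

**Theorem 3.** *Let $X\subset\mathbb P^n_{\mathbb Q}$ be integral of dimension $m$ and degree $d$, and let $\theta,\varepsilon>0$. Then $X(B)$ is covered by $O(B^{m\theta+\varepsilon})$ points together with, for each $1\le k\le m$, at most $O(B^{(m-k)\theta+\varepsilon})$ integral subvarieties of $X$ of dimension $k$ and degree at most $\big(\frac{k+1}{k\theta}\big)^k$. The constants depend only on $n,d,\theta,\varepsilon$.*

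### Method

Walsh [W] constructs an auxiliary form by playing Siegel's lemma against $p$-adic divisibility. We run such an argument on varieties whose degree is a power of $B$. The resulting form has degree governed by the *equations* of the variety, rather than by its degree (Lemma 5). Here we adapt the distinction between points of low and high multiplicity from Binyamini, Cluckers and Kato [BCK], and use a Hilbert function estimate of Chardin–Philippon type [CP].

Iteration gives the covering theorem. Since $\theta(m,3)<1$, it leaves only points on lines of height $O(B^{1-2\eta_m})$. We count these by induction on the height. The use of linear subspaces and their heights in this subject goes back to Browning and Heath-Brown [BH].

## 2. Conventions and standard results

We write $|x|$ for the maximum norm and assume $B\ge2$. "Integral" means integral over $\mathbb Q$. The degree of a reducible closed set is the sum of the degrees of its components. A form **cuts $S$ on $Y$** if it has rational coefficients, vanishes on $S\cap Y$, and does not vanish identically on $Y$.

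We use three standard uniformity facts.

- A set defined by algebraic conditions of bounded complexity, with quantifiers over $\mathbb C$ allowed, has Zariski closure of bounded degree.
- A closed set of degree $\delta$ is the zero set of forms of degree at most $\delta$.
- A nonzero complex polynomial of degree at most $D$ is nonzero at some integer point with coordinates in $[0,D]$.

We also use the following results.

**(A) The trivial bound.** $N(Z,B)\ll_n(\deg Z)B^{\dim Z+1}$ for closed $Z\subset\mathbb P^n$.

**(B) Quadrics** [HB, Theorem 2]. A geometrically integral $Y\subset\mathbb P^n$ of degree $2$ satisfies $N(Y,B)\ll_{n,\varepsilon}B^{\dim Y+\varepsilon}$. (A coordinate projection of the span of $Y$ reduces this to the case of a hypersurface.)

**(C) Walsh's theorem** [W, Theorem 1.3]. If $Y\subset\mathbb P^{k+1}$ is an integral hypersurface of degree $\delta$, then a form of degree $O_{k,\delta}(B^{\theta(k,\delta)})$ cuts $Y(B)$ on $Y$.

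**(D) Chardin's bound** [Ch]. The Hilbert function of a reduced closed set $W\subset\mathbb P^n$ of pure dimension $k$ satisfies $h_W(M)\le(\deg W)\binom{M+k}{k}\le(\deg W)(M+1)^k$.

**(E) Lattices.** Let $\Lambda\subset\mathbb P^n$ be a rational linear space of dimension $r-1$. Let $\Gamma_\Lambda$ be its lattice of integer vectors and $H(\Lambda)$ the covolume. Let $\nu_\Lambda(R)$ count the $x\in\Gamma_\Lambda$ with $|x|\le R$. The successive minima $1\le\mu_1\le\dots\le\mu_r$ satisfy
$$\prod\mu_i\asymp_n H(\Lambda),\qquad \nu_\Lambda(R)\asymp_n\prod(1+R/\mu_i).$$
Hence, for $1\le L\le B$,
$$\nu_\Lambda(B)\ll_n (B/L)^r\nu_\Lambda(L),\qquad \nu_\Lambda(B)\ll_n \frac{B^r}{H(\Lambda)}+(B/L)^{r-1}\nu_\Lambda(L).\tag{1}$$
For the second bound, distinguish the cases $\mu_r\le B$ and $\mu_r>B$. If $r\ge2$, lattice point counting and Möbius inversion give
$$N(\Lambda,B)=c_\Lambda B^r+O_n(B^{r-1}\log B),\tag{2}$$
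where
$$c_\Lambda=\frac{\operatorname{vol}_r\{x\in\Gamma_\Lambda\otimes\mathbb R:|x|\le1\}}{2\zeta(r)H(\Lambda)}\asymp_n\frac1{H(\Lambda)}.$$

## 3. Auxiliary forms

The first lemma is a version of the lower bound in [CP]. We include a proof.

**Lemma 4.** *Let $V\subset\mathbb P^n$ be the zero set of forms of degree at most $D$, and let $W$ be a union of $k$-dimensional irreducible components of $V$. Then $h_W(M)\ge(\deg W)(M/2)^k/k!$ for $M\ge2nD$.*

*Proof.* Work over $\mathbb C$. Put $\delta=\deg W$ and $r=n-k$. We may assume $r\ge1$.

In general affine coordinates, a general fibre of the projection $(x_1,\dots,x_k):W\to\mathbb A^k$ consists of $\delta$ points $z_1,\dots,z_\delta\in\mathbb A^r$. The projection is étale at these points, and they lie on no other component of $V$. Restrict the equations of $V$ to this $\mathbb A^r$ and take $r$ general linear combinations $g_1,\dots,g_r$. Each $z_l$ is an isolated common zero of the $g_i$.

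Write $g_i(v)-g_i(u)=\sum_ja_{ij}(u,v)(v_j-u_j)$ with $\deg a_{ij}<D$. Using the local Grothendieck residue, define
$$q_l(u)=\operatorname{Res}_{v=z_l}\frac{\det(a_{ij}(u,v))\,dv}{g_1(v)\cdots g_r(v)} .$$
This is a polynomial of degree at most $nD$. The transformation law for residues [GH, §5.1] gives $q_l(z_l)=1$.

If $l'\ne l$, Cramer's rule shows that each $(v_j-z_{l',j})\det(a(z_{l'},v))$ lies in $(g_1,\dots,g_r)$. One of the factors $v_j-z_{l',j}$ is a unit at $z_l$, so $q_l(z_{l'})=0$.

Thus the $q_l$ are linearly independent on this fibre, and hence on all nearby fibres. As functions on $W$, they are therefore linearly independent over $\mathbb C[x_1,\dots,x_k]$. This gives $h_W(M)\ge\delta\binom{M-nD+k}{k}$. ∎

**Lemma 5 (large degree).** *For all $n$ and $\varepsilon>0$ there is an integer $a$ with the following property. Let $Y\subset\mathbb P^n$ be integral, of dimension $k\ge1$ and degree $\delta>a$. Suppose $Y$ is a component of the zero set of some rational forms of degree at most $D$. Then a form of degree $O_{n,\varepsilon}(DB^\varepsilon)$ cuts $Y(B)$ on $Y$.*

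*Proof.* Put $u=\lceil n/\varepsilon\rceil$, $M=2nD$, $t=2uM$ and $h=h_Y$. Choose $a$ so that, for every $1\le k\le n$,
$$s:=\binom{a+k+1}{k+1}>2\,k!\,(12au)^k .\tag{3}$$
By Bertrand's postulate there is a set $\mathcal P$ of $O_{n,\varepsilon}(1)$ primes such that
$$p^u>(n+1)B\ \text{ and }\ p\ll_{n,\varepsilon}B^{1/u}\quad(p\in\mathcal P),\qquad \prod_{p\in\mathcal P}p>s!\,B^{as}.$$

Let $I$ be the intersection of the ideal of $Y$ with $\mathbb Z[x]$. Then $(\mathbb Z[x]/I)_i$ is free of rank $h(i)$. For $p\in\mathcal P$ and $\xi\in\mathbb P^n(\mathbb F_p)$, normalize a coordinate $\xi_j$ to be $1$. Let $\mathfrak m\subset\mathbb Z[x]$ be the kernel of evaluation at $\xi$, and put
$$A_\xi=\mathbb Z[x]/\big(I+(x_j-1)+\mathfrak m^t\big),\qquad \lambda(\xi)=\dim_{\mathbb F_p}A_\xi/pA_\xi .$$
Since $p^t$ kills $A_\xi$, we have $\#A_\xi\le p^{t\lambda(\xi)}$. Call $\xi$ *light* if $\lambda(\xi)\le h(M)/2$, and *heavy* otherwise.

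*Light classes.* Let $\xi$ be light, so that $\#A_\xi\le p^{uMh(M)}$. Take $h(M)$ monomials of degree $M$ that are linearly independent on $Y$. By the pigeonhole principle, some nontrivial integer combination $G_\xi$ of them, with coefficients of size at most $p^{uM}$, maps to zero in $A_\xi$.

Let $x$ be a primitive vector representing a point of $Y(B)$ that reduces to $\xi$. Evaluation at $x/x_j$ shows that $p^t\mid G_\xi(x)$. But
$$|G_\xi(x)|\le p^{uM}\big((n+1)B\big)^M<p^t .$$
Hence $G_\xi(x)=0$.

*Heavy classes.* We claim that no $s$ heavy points $\xi_1,\dots,\xi_s\in\mathbb P^n(\mathbb F_p)$ impose independent conditions on forms of degree $a$.

Suppose they do. Choose forms $q_i$ of degree $a$ that are nonzero at $\xi_i$ and zero at the other $\xi_l$. The forms $q_i^tg$ with $\deg g=t$ map onto $A_{\xi_i}/p$, and map to zero in $A_{\xi_l}/p$ for $l\neq i$. So by (D),
$$\tfrac12s\,h(M)<\sum_i\lambda(\xi_i)\le h\big((a+1)t\big)\le\delta(3at)^k .$$
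Lemma 4 gives $h(M)\ge\delta(M/2)^k/k!$. This contradicts (3) and proves the claim.

A general projection maps $Y$ onto a hypersurface of degree $\delta>a$ in $\mathbb P^{k+1}$, so $h(a)\ge s$. Take $s$ monomials of degree $a$ that are linearly independent on $Y$. Let $S_0\subset Y(B)$ consist of the points whose reduction is heavy for every $p\in\mathcal P$.

By the claim, the determinant of these monomials at any $s$ points of $S_0$ is divisible by every $p\in\mathcal P$. Its size is at most $s!B^{as}$, so it is zero. Hence a form $G_0$ of degree $a$ cuts $S_0$ on $Y$.

Since $Y$ is integral, the product of $G_0$ and all the $G_\xi$ cuts $Y(B)$ on $Y$. Its degree is $\ll a+M\sum_{p\in\mathcal P}p^n\ll DB^\varepsilon$. ∎

**Lemma 6 (bounded degree).** *If $Y\subset\mathbb P^n$ is integral of dimension $k\ge1$ and degree $\delta$, then a form of degree $O_{n,\delta}(B^{\theta(k,\delta)})$ cuts $Y(B)$ on $Y$.*

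*Proof.* For $\delta=1$, use (A) and linear algebra. For $\delta\ge2$, general linear forms $l_0,\dots,l_{k+1}$ have two properties:

- the monomials of degree $\delta-1$ in the $l_i$ are linearly independent on $Y$;
- $l_0,\dots,l_k$ are linearly independent on the tangent space at a fixed smooth complex point of the affine cone over $Y$.

Both follow from the nonvanishing of a nonzero polynomial of degree $O_{n,\delta}(1)$ in the coefficients of the $l_i$. So we may take these coefficients to be integers of size $O_{n,\delta}(1)$. The closure of the image of $Y$ in $\mathbb P^{k+1}$ is then an integral hypersurface of degree exactly $\delta$. Apply (C), taking a form of positive degree, and pull it back. ∎

The next lemma is Salberger's global determinant method, applied uniformly to the linear sections of a triple cover. Compare [W, §2] and [BCSSV].

**Lemma 7.** *Let $F$ be as in Theorem 1(b), allowing $m=1$. Let $\Lambda\subset\mathbb P^m$ be a rational linear space of dimension $k\ge1$ such that $F|_\Lambda$ is irreducible over $\mathbb Q$. Then a form of degree $O_{F,\varepsilon}(B^{\theta(k,3)+\varepsilon})$ cuts $T_F(B)$ on $\Lambda$.*

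*Proof.* We may assume that $B$ is large. If $\Lambda(B)$ does not span $\Lambda$, a linear form suffices. Otherwise, choose $k+1$ coordinates that are independent on $\Lambda$. On $\Lambda$ the other coordinates are linear combinations of these, with rational coefficients of height $B^{O(1)}$.

After rescaling $y$, the polynomial $F|_\Lambda$ becomes a monic cubic $f(y,x)$ with integer coefficients of size $B^{O(1)}$. It suffices to treat the solutions of $f=0$ with $x\in\mathbb Z^{k+1}$ primitive and $|x|\le B$. For these, $y$ is an integer of size $B^{O(1)}$.

If $f$ is not absolutely irreducible, it is a product of three distinct conjugate factors $y-g_i(x)$. A rational solution annihilates all three, so the discriminant is the required form. Assume now that $f$ is absolutely irreducible.

Let $M=\lceil B^{\theta(k,3)+\varepsilon}\rceil$. There are $s=3M^k/k!+O(M^{k-1})$ monomials $y^ix^\beta$ with $0\le i\le2$ and $ie+\sum\beta_j=M$. Suppose that their determinant $\Delta$ at some $s$ solutions is nonzero. Then
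$$\log|\Delta|\le sM\log B+O(s\log B).\tag{4}$$

Call $p$ *good* if $f$ is absolutely irreducible modulo $p$ and its discriminant is a nonzero polynomial modulo $p$. By Noether's theorem [Sch, Ch. V, Theorem 2A], the product of the other primes is at most $B^{O(1)}$. They therefore contribute $O(\log\log B)$ to $\sum(\log p)/p$.

Fix a good $p$. Sort the solutions by their class $\xi$ modulo $p$, up to weighted scaling. After scaling by $p$-adic units, the solutions in one class have $x_j=1$ for a fixed $j$. Their remaining $x$-coordinates are $c_\xi+pz$ with $z\in\mathbb Z_p^k$.

On this class each monomial is a $\mathbb Z_p$-linear combination of the functions $y^i(pz)^\beta$ with $i\le2$. If the discriminant is nonzero at $\xi$, Hensel's lemma expresses $y$ as a power series in $pz$ over $\mathbb Z_p$, and only $i=0$ is needed. By the Lang–Weil estimate, the number of pairs $(\xi,i)$ needed is at most some $n_p=p^k(1+O(p^{-1/2}))$.

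Extend these functions by zero to the other classes and expand $\Delta$ by multilinearity. Each nonzero term involves $s$ distinct functions. At most $n_p(j+k)^k/k!$ of them have degree less than $j$ in $pz$. Hence
$$v_p(\Delta)\ge\sum_{j\ge1}\max\Big(0,\,s-\frac{n_p(j+k)^k}{k!}\Big)\ge\frac{ks}{k+1}\Big(\frac{k!\,s}{n_p}\Big)^{1/k}-O(s).$$
The right side is at least $\frac{sM}{\theta(k,3)p}(1-O(p^{-1/2}))-O(s)$. Summing over good $p\le M$ with weight $\log p$ gives
$$\log|\Delta|\ge sM\Big(\frac{\log M}{\theta(k,3)}-O(\log\log B)\Big),$$
which contradicts (4).

So a nonzero combination $g$ of the monomials vanishes at all the solutions. Since $\deg_yg\le2$, the resultant $\operatorname{Res}_y(f,g)$ is a nonzero form of degree $3M$. It vanishes at the required points. ∎

## 4. The covering theorem

**Proposition 8.** *Let $X\subset\mathbb P^n$ be integral of dimension $m$ and degree $d$, possibly $X=\mathbb P^n$. Let $S\subset X(B)$ and $\theta,\varepsilon>0$. Then $S$ is covered by integral subvarieties of $X$ such that:*

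1. *for each $0\le k\le m$, at most $O(B^{(m-k)\theta+\varepsilon})$ of them have dimension $k$;*
2. *each member $Y$ of positive dimension has degree $O(1)$, and no form of degree at most $B^\theta$ cuts $S$ on $Y$.*

*The constants depend only on $n,d,\theta,\varepsilon$.*

*Proof.* Take $a$ from Lemma 5. Call an integral $Y$ *terminal* if $\deg Y\le a$ and no form of degree at most $B^\theta$ cuts $S$ on $Y$.

We build the cover in stages $k=m,m-1,\dots,0$. At the start of stage $k$ we have an integer $D_k$ with
$$\max(d,B^\theta)\le D_k\ll B^{\theta+(m-k)\varepsilon},$$
and $O((\log B)^{m-k})$ closed sets $V\subset X$, each defined by rational forms of degree at most $D_k$. Every point $x\in S$ not yet covered lies on one of these sets with $\dim_xV\le k$. At stage $m$ we take $V=X$.

Fix $V$. Intersecting $X$ with one equation at a time, Bézout's theorem gives
$$\sum_Y(\deg Y)D_k^{\dim Y}\le dD_k^m,$$
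where $Y$ runs over the components of $V$. So the $k$-dimensional components have total degree at most $dD_k^{m-k}$. If $k=0$, add them all to the cover and stop. If $k\ge1$, add the terminal ones, and let $W_0$ be the union of the other $k$-dimensional components.

By Lemma 5 and the definition of terminal, for each component $Y$ of $W_0$ some form $G_Y$ of positive degree at most $D'$ cuts $S$ on $Y$. Here $D'$ is an integer with $D_k\le D'\ll D_kB^\varepsilon$. Put $M=CD'$, where $C$ is a large integer depending on $n$.

We now cut many components at once. Given a nonempty union $W_i$ of components of $W_0$, put
$$Z_i=\bigcup_{Y\subset W_i}\big(Y\cap\{G_Y=0\}\big).$$
This set contains $S\cap W_i$, has pure dimension $k-1$, and has degree at most $D'\deg W_i$. Let $W_{i+1}$ be the union of those components of $W_i$ on which every form of degree $M$ in the ideal of $Z_i$ vanishes. Lemma 4 and (D) give
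$$(\deg W_{i+1})\frac{(M/2)^k}{k!}\le h_{W_{i+1}}(M)\le h_{Z_i}(M)\le D'(\deg W_i)(M+1)^{k-1}.$$
For large $C$ this implies $\deg W_{i+1}\le\frac12\deg W_i$. So $W_i$ is empty after $O(\log B)$ steps.

Let $G_i$ be a general rational form of degree $M$ in the ideal of $Z_i$. It vanishes on $S\cap W_i$. The only components of $W_i$ on which it vanishes are those of $W_{i+1}$. Put
$$V_i=V\cap\{G_0=\dots=G_i=0\}.$$

Suppose $x\in S\cap V$ is still uncovered and $\dim_xV\le k$. If $x\notin W_0$, then $\dim_xV\le k-1$. Otherwise $x\in W_i\setminus W_{i+1}$ for some $i$, and then $x\in V_i$. Every $k$-dimensional component of $V$ through $x$ belongs to $W_j$ but not to $W_{j+1}$ for some $j\le i$, so $G_j$ does not vanish on it. Hence $\dim_xV_i\le k-1$.

The sets $V$ and $V_i$ therefore serve for the next stage, with $D_{k-1}=M$. Rescaling $\varepsilon$ completes the proof. ∎

*Proof of Theorem 3.* We may assume that $B$ is large. Apply Proposition 8 with $S=X(B)$. By Lemma 6, a member of dimension $k\ge1$ and degree $\delta$ must satisfy $\theta(k,\delta)\ge\theta$. This is the stated bound on $\delta$. ∎

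## 5. Linear spaces through a general point

We treat Theorems 2 and 1(b) together. Let $m\ge2$, and let $\pi:X\to\mathbb P^n$ be one of the following.

- **Case I.** $X$ is as in Theorem 2 and $\pi$ is the inclusion. Constants may depend on $d,n,\varepsilon$.
- **Case II.** $X=\{F=0\}\subset\mathbb P(e,1,\dots,1)$ and $\pi(y,x)=x$. Here $n=m$ and $d=3$. Constants may depend on $F,\varepsilon$.

Put $T=\pi(X(\mathbb Q))$. Call a rational linear space $\Lambda$ **split** if $\pi$ has a section over $\Lambda$ defined over $\mathbb Q$. Then $\Lambda(\mathbb Q)\subset T$.

In Case I, split means $\Lambda\subset X$. In Case II, a section is a form $g$ of degree $e$ on $\Lambda$ with $F(g(x),x)=0$. A reducible cubic has a linear factor, so $\Lambda$ is split exactly when $F|_\Lambda$ is reducible over $\mathbb Q$.

For $P\in X(\mathbb C)$, let $C_P$ be the union of $\pi(P)$ and all complex lines through $\pi(P)$ over which $\pi$ has a section through $P$. It is a cone with vertex $\pi(P)$. Part (iii) below is a variant of B. Segre's theorem on varieties with many lines.

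**Lemma 9.** *There is a hypersurface $E\subset\mathbb P^n$ over $\mathbb Q$, of bounded degree and not containing $\pi(X)$, such that the following hold whenever $\pi(P)\notin E$.*

(i) *$C_P$ is defined by forms of bounded degree, which are rational if $P$ is.*

(ii) *A linear space $\Lambda\ni\pi(P)$ lies in $C_P$ if and only if $\pi$ has a section over $\Lambda$ through $P$. This section is unique, and it is defined over $\mathbb Q$ if $P$ and $\Lambda$ are.*

(iii) *All components of $C_P$ over $\mathbb C$ have dimension at most $m-2$, except possibly one, which is an $(m-1)$-plane.*

*Proof.* Let the vector $w$ represent $\pi(P)$. In Case I, (ii) is clear. For (i), take the coefficients in $t$ of $g(w+tv)$, where $g$ runs over equations of $X$ of degree at most $d$.

In Case II, let $E$ contain the discriminant locus, and write $P=(y_0,w)$. There is a unique power series $\phi(v)$ with $\phi(0)=y_0$ and $F(\phi(v),w+v)=0$. It has rational coefficients if $y_0$ and $w$ are rational. Let $\phi_i$ be its homogeneous parts, and put $\psi=\sum_{i\le e}\phi_i$.

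A section $g$ over $\Lambda$ through $P$ must satisfy $g(w+v)=\phi(v)$ on $\Lambda$. So it is unique, and its existence forces $\phi_i|_\Lambda=0$ for all $i>e$. Conversely, if these parts vanish, then $g(x)=\psi(x-w)$ is a root of $F|_\Lambda$. It is a form of degree $e$, because factors of a weighted homogeneous polynomial are weighted homogeneous.

Homogeneity also gives $\phi(bw+tv)=\sum_i(1+b)^{e-i}t^i\phi_i(v)$. Hence $C_P=\{v:\phi_i(v)=0\text{ for all }i>e\}$, which proves (ii). This condition on $v$ is equivalent to $F(\psi(tv),w+tv)=0$ identically in $t$, which proves (i).

The set of $P$ where (iii) fails is constructible, defined over $\mathbb Q$, and of bounded complexity. It suffices to show that it is not dense in $X$, since we may then enlarge $E$ to contain its image.

Suppose it is dense. For $P$ in this set, either $\dim C_P=m$, or the $(m-1)$-dimensional part of $C_P$ has degree at least $2$. So a general linear space $\Pi\ni\pi(P)$ of codimension $m-2$ contains two distinct lines of $C_P$ through $\pi(P)$.

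The variety of pairs $(P,\Pi)$ with $\pi(P)\in\Pi$ is irreducible. Hence, for general $\Pi$, a general point of $\pi^{-1}(\Pi)$ lies on two distinct curves in $\pi^{-1}(\Pi)$ that map isomorphically onto lines. By Bertini's theorem, $\pi^{-1}(\Pi)$ is an irreducible surface.

On a resolution of this surface, the pullback $h$ of the hyperplane class has $h^2=d$. There are only countably many irreducible curves of negative self-intersection. Choosing the point off all of them, we obtain distinct irreducible curves $C_1,C_2$ with
$$h\cdot C_i=1,\qquad C_i^2\ge0,\qquad C_1\cdot C_2\ge1 .$$
The Hodge index theorem gives
$$2d\le h^2\,(C_1+C_2)^2\le\big(h\cdot(C_1+C_2)\big)^2=4,$$
contradicting $d\ge3$. ∎

Let $\mathcal D$ be the set of split $(m-1)$-planes. For $m\ge3$, let $\mathcal M$ be the set of rational $(m-2)$-planes that are components of $C_P$ for some $P\in X(\mathbb Q)$ with $\pi(P)\notin E$. These are split by Lemma 9(ii). For $m=2$, put $\mathcal M=\emptyset$.

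**Lemma 10.**

(a) *Each point outside $E$ lies on $O(1)$ members of $\mathcal D\cup\mathcal M$.*

(b) *For $R\ge1$, we have $\#\{\Lambda\in\mathcal D:H(\Lambda)\le R\}\ll R^{2/3+\varepsilon}$. Consequently*
$$\sum_{\Lambda\in\mathcal D,\ H(\Lambda)\ge R}H(\Lambda)^{-1}\ll R^{-1/3+\varepsilon}.$$

*Proof.* (a) Let $z\in\Lambda\setminus E$. Since $z$ has at most three preimages, it suffices to show that $\Lambda$ is a component of $C_Q$ for some $Q\in\pi^{-1}(z)$. For $\Lambda\in\mathcal D$ this follows from Lemma 9(ii) and (iii).

Let $\Lambda\in\mathcal M$ be a component of $C_P$, let $\tau$ be its section through $P$, and put $Q=\tau(z)$. Then $\Lambda\subset C_Q$. If $\Lambda$ is not a component of $C_Q$, it lies in an $(m-1)$-plane $\Lambda'\subset C_Q$. By uniqueness, the section over $\Lambda'$ through $Q$ extends $\tau$, so it passes through $P$. Then $\Lambda'\subset C_P$, a contradiction.

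(b) Only $O(1)$ members of $\mathcal D$ lie in $E$, since they are components of $\pi(X)\cap E$. Let $\Lambda\in\mathcal D$ be any other member. A general linear space $\Pi$ of codimension $m-1$ has two properties:

- $\pi^{-1}(\Pi)$ is a geometrically integral curve of degree $d$ (in Case II, $F|_\Pi$ is absolutely irreducible);
- $\Pi\cap\Lambda$ is a single point outside $E$.

These conditions have bounded complexity, uniformly in $\Lambda$. So we can choose $\Pi$ defined by equations with bounded integer coefficients. There are $O(1)$ such $\Pi$.

The coordinates of $\Pi\cap\Lambda$ are linear forms in the Plücker coordinates of $\Lambda$, with bounded integer coefficients. This point therefore lies in $T\cap\Pi$ and has height $O(H(\Lambda))$. By Lemma 6 or Lemma 7 with $k=1$, and Bézout's theorem, $N(T\cap\Pi,R)\ll R^{2/3+\varepsilon}$. Now apply (a). The last assertion follows by dyadic summation. ∎

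## 6. Proofs of Theorems 1 and 2

### Reductions

Theorem 1(b) implies Theorem 1(a) in the same dimension, by the following standard argument (compare [Br, Lemma 3]). Choose a generator of $\mathbb Q(Z)$ over $\mathbb Q(x_1,\dots,x_m)$ whose monic minimal polynomial has coefficients in $\mathbb Z[x_1,\dots,x_m]$. Homogenize it, giving $y$ a sufficiently large weight $e$. This yields an irreducible $F$ such that $f(Z(\mathbb Q))$ lies in the union of $T_F$ and a hypersurface. If $F$ is not absolutely irreducible, then $T_F$ lies in the discriminant locus, as in Lemma 7. Hypersurfaces contribute $O(B^m)$ by (A).

For $m=1$, Lemmas 6 and 7 give the upper bound $O(B)$ in both cases. Let $m\ge2$, and assume the upper bounds of both theorems in smaller dimensions. Then every integral $Y\subset\mathbb P^n$ of dimension $1\le k<m$ and bounded degree at least $2$ satisfies
$$N(Y,R)\ll R^{k+\varepsilon}\qquad(R\ge1).\tag{5}$$
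For geometrically integral $Y$ this is the induction hypothesis or (B). Otherwise the rational points lie in the intersection of two conjugate components, and (A) applies.

Put
$$\eta=\eta_m,\qquad\sigma=2\eta,\qquad L=B^{1-\sigma}.$$
Then $\theta(m,3)=1-2m\sigma$ and $\sigma<1/20$. Let $U_B$ be the union of the $\Lambda\in\mathcal D$ with $H(\Lambda)\le B^{1/2}$.

### The main term

By Lemma 10(b), $U_B$ is a union of $O(B^{1/3+\varepsilon})$ planes. Any two of them share $O(B^{m-1})$ points of height at most $B$. The same lemma gives
$$\sum_{\Lambda\in\mathcal D,\ H(\Lambda)>B^{1/2}}\frac{B^m}{H(\Lambda)}\ll B^{m-1/6+\varepsilon}.\tag{6}$$
So (2) yields
$$N(U_B,B)=cB^m+O(B^{m-1/6+\varepsilon}),\tag{7}$$
where
$$c=\sum_{\Lambda\in\mathcal D}c_\Lambda\ll1 .\tag{8}$$
Clearly $c>0$ exactly when $\mathcal D\ne\emptyset$.

### The remaining points

**Proposition 11.** *Let $m\le\alpha\le m+1$, and suppose that $N(T,R)\ll R^\alpha$ for all $R\ge1$. Then $N(T\setminus U_B,B)\ll B^{\alpha-\eta}$.*

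This proposition finishes both proofs. Its hypothesis holds for $\alpha=m+1$ by (A). If it holds for $\alpha$, then by (7) it holds for $\max(m,\alpha-\eta)$. After a number of steps depending only on $m$, it holds for $\alpha=m$. One more application gives $N(T,B)=cB^m+O(B^{m-\eta})$.

*Proof of Proposition 11.* We may assume that $B$ is large, and we take $\varepsilon$ small in terms of $m$. Since $\alpha\ge2$, summing over multiples of primitive vectors gives
$$\#\{w\in\mathbb Z^{n+1}\setminus\{0\}:|w|\le R,\ [w]\in T\}\ll R^\alpha .\tag{9}$$

**Step 1: points on $E$.** The set $\pi(X)\cap E$ has bounded degree and pure dimension $m-1$. Its nonlinear components contribute $O(B^{m-1+\varepsilon})$ by (5). Non-split linear components occur only in Case II. They contribute $O_F(B^{m-1})$ by Theorem 1(a) in dimension $m-1$. A split component not contained in $U_B$ has height greater than $B^{1/2}$, and contributes $O(B^{m-1/2})$ by (1) with $L=1$.

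**Step 2: reduction to lines of small height.** Apply Proposition 8 to $S=T(B)\subset\pi(X)$, with $\theta=\theta(m,3)+\varepsilon$.

By Lemma 6, every positive-dimensional member of the cover has degree at most $2$. Every positive-dimensional linear member is split: this is automatic in Case I, and follows from Lemma 7 in Case II. In particular, $\pi(X)$ is not a member.

Consider a member of dimension $k\le m-1$ that is a point, or has degree $2$, or is linear of height greater than $B^{1-m\sigma}$. By (5) and (1), it contains $O(B^{k+m\sigma})$ points of height at most $B$. All such members together contribute
$$\ll\sum_{k=0}^{m-1}B^{(m-k)(1-2m\sigma)+k+m\sigma+O(\varepsilon)}\ll B^{m-m\sigma+O(\varepsilon)}\ll B^{m-\sigma}.$$

Every other member is a split space $\Lambda$ of dimension $1\le k<m$ with $H(\Lambda)\le B^{1-m\sigma}$. Let $x\in\Gamma_\Lambda$ be primitive with $|x|\le B$. The projection of $\Gamma_\Lambda$ orthogonal to $x$ is a lattice of rank $k$ and covolume $\asymp H(\Lambda)/|x|$. By Minkowski's theorem, $x$ lies on a rational line $\ell\subset\Lambda$ with
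$$H(\ell)\ll|x|\big(H(\Lambda)/|x|\big)^{1/k}\le B^{1-m\sigma/k}\le L .$$

It remains to count the points of height at most $B$, outside $U_B$, that lie on split lines $\ell\not\subset E$ with $H(\ell)\ll L$.

Let $\ell$ be such a line. Choose independent $v,w_0\in\Gamma_\ell$ whose norms are the minima $\mu_1,\mu_2$. The vectors
$$w=w_0+jv,\qquad 0\le j\le2(\deg E)\mu_2/\mu_1,$$
represent distinct points of $\ell$, of which at most $\deg E$ lie on $E$. Let $\Omega_\ell$ be the set of those vectors not on $E$. Then
$$\#\Omega_\ell\ge\mu_2/\mu_1,\qquad |w|\asymp\mu_2,\qquad |v||w|\ll L\quad(w\in\Omega_\ell).\tag{10}$$

**Step 3: lines contained in a member of $\mathcal D\cup\mathcal M$.** Let $\mathcal F$ be the set of members of $\mathcal D\cup\mathcal M$ that contain one of our lines and are not contained in $U_B$. By (10), each $\Lambda\in\mathcal F$ contains an integer vector $w$ outside $E$ with $|w|\ll L$.

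Write $E$ also for a form defining $E$. For $z\in\Gamma_\Lambda$, the polynomial $j\mapsto E(z+jw)$ has leading coefficient $E(w)\ne0$. So it is nonzero at some integer $0\le j\le\deg E$. It follows that $\Gamma_\Lambda$ has $\gg\nu_\Lambda(L)$ vectors of norm $O(L)$ outside $E$.

All these vectors represent points of $T$. Lemma 10(a) and (9) therefore give
$$\sum_{\Lambda\in\mathcal F}\nu_\Lambda(L)\ll L^\alpha .$$
Apply the first bound in (1) to members of $\mathcal M$, and the second to members of $\mathcal D$. With (6), we obtain
$$\sum_{\Lambda\in\mathcal F}\nu_\Lambda(B)\ll B^{m-1/6+\varepsilon}+(B/L)^{m-1}L^\alpha\ll B^{\alpha-\sigma}.$$

**Step 4: the other lines.** Let $\ell$ be one of our lines that lies in no member of $\mathcal D\cup\mathcal M$. Take $w\in\Omega_\ell$, and let $P$ be the rational point above $[w]$ on a rational section over $\ell$. Then $\ell$ lies in a $\mathbb Q$-irreducible component $Y$ of $C_P$.

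By Lemma 9 and the assumption on $\ell$, either $\dim Y\le m-3$, or $\dim Y=m-2$ and $\deg Y\ge2$. In particular $m\ge3$. In both cases, (A) and (5) give $N(Y,R)\ll R^{m-2+\varepsilon}$.

For fixed $w$ there are $O(1)$ choices of $P$ and $Y$. The vector $v$ is primitive, lies on $Y$, and has norm $O(L/|w|)$. So it has $O((L/|w|)^{m-2+\varepsilon})$ possible values. The pair $(v,w)$ determines $\ell$.

Since $\mu_2\ll L\le B$, (10) gives
$$\nu_\ell(B)\ll\frac{B^2}{\mu_1\mu_2}\ll\sum_{w\in\Omega_\ell}\frac{B^2}{|w|^2}.$$
Sum over $\ell$, and group the vectors $w$ into dyadic ranges $|w|\asymp R\ll L$. By (9), and because $\alpha\ge m\ge3$,
$$\sum_\ell\nu_\ell(B)\ll\sum_R R^\alpha\Big(\frac LR\Big)^{m-2+\varepsilon}\frac{B^2}{R^2}\ll B^{2+2\varepsilon}L^{\alpha-2}\ll B^{\alpha-\sigma+2\varepsilon}.$$

Since $\sigma=2\eta$, each of the four steps contributes $O(B^{\alpha-\eta})$. This proves Proposition 11, and with it Theorems 1 and 2. ∎

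## References

[BCK] G. Binyamini, R. Cluckers, F. Kato, *Sharp bounds for the number of rational points on algebraic curves and dimension growth, over all global fields*, arXiv:2401.03982.

[BCN] G. Binyamini, R. Cluckers, D. Novikov, *Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth*, arXiv:2302.04209.

[BCSSV] T. Buggenhout, R. Cluckers, P. Salberger, T. Santens, F. Vermeulen, *Serre's question on thin sets in projective space*, arXiv:2506.13471.

[BH] T. D. Browning, D. R. Heath-Brown, *Counting rational points on hypersurfaces*, J. reine angew. Math. 584 (2005).

[BHS] T. D. Browning, D. R. Heath-Brown, P. Salberger, *Counting rational points on algebraic varieties*, Duke Math. J. 132 (2006).

[BPW1] D. Bonolis, L. B. Pierce, K. Woo, *Counting integral points in thin sets of type II: singularities, sieves, and stratification*, arXiv:2505.11226.

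[BPW2] D. Bonolis, L. B. Pierce, K. Woo, *Counting points in thin sets: a survey*, arXiv:2603.23334.

[Br] N. Broberg, *Rational points on finite covers of $\mathbb P^1$ and $\mathbb P^2$*, J. Number Theory 101 (2003).

[CCDN] W. Castryck, R. Cluckers, P. Dittmann, K. H. Nguyen, *The dimension growth conjecture, polynomial in the degree and without logarithmic factors*, Algebra Number Theory 14 (2020).

[Ch] M. Chardin, *Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique*, Bull. Soc. Math. France 117 (1989).

[CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).

[DG] *The dimension growth conjecture in degree three*, preprint, arXiv:2612.12301.

[GH] P. Griffiths, J. Harris, *Principles of Algebraic Geometry*, Wiley, 1978.

[HB] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).

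[HP] D. R. Heath-Brown, L. B. Pierce, *Counting rational points on smooth cyclic covers*, J. Number Theory 132 (2012).

[Sa] P. Salberger, *Counting rational points on projective varieties*, Proc. London Math. Soc. 126 (2023).

[Sch] W. M. Schmidt, *Equations over Finite Fields: An Elementary Approach*, Lecture Notes in Math. 536, Springer, 1976.

[Se] J.-P. Serre, *Lectures on the Mordell–Weil Theorem*, 3rd ed., Vieweg, 1997.

[W] M. N. Walsh, *Bounded rational points on curves*, Int. Math. Res. Not. (2015).
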